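# Sharp forbidden-intersection bounds and the chromatic number of Euclidean space

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine, up to a factor $2^{o(n)}$, how large two families in two layers of the cube can be when one intersection size is forbidden between them. This is the sharp form of the two-family Frankl–Rödl theorem, for all parameters. In particular, the answer to Erdős's problem of forbidding the intersection size $\lfloor n/4\rfloor$ is $(1.9378\ldots+o(1))^n$. The same method gives $\chi(\mathbb R^n)\ge(1+\sqrt2-o(1))^n$, where the best previous base was $2$ and the best upper base is $2.598\ldots$. It also shows that the sphere of radius $R$ has chromatic number $(2R+o(1))^n$ for $1/2<R\le\sqrt3/2$, the full range in which this formula holds.

## 1. Introduction

Write $[n]^{(a)}$ for the family of $a$-subsets of $[n]$, and identify sets with their indicator vectors. The function $h$ is binary entropy in bits. The Shannon entropy $H$ uses natural logarithms.

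### 1.1 Forbidden intersections

Long [17] studied families in which one intersection size is forbidden between prescribed pairs of layers. His main tool was the theorem of Frankl and Rödl [8] that forbidding one intersection size of linear order forces an exponential loss. We determine that loss.

Frankl and Rödl answered a question of Erdős by proving that a family with no intersection of size $\lfloor n/4\rfloor$ has at most $1.99^n$ members; see the survey [5]. For a fixed forbidden size and large $n$, the exact answer is due to Frankl and Füredi [7].

In the linear range, the Frankl–Wilson theorem [9] gives sharp exponents in many cases, but it concerns a single family and needs a prime-power hypothesis. For example, the largest subset of $\{0,1\}^n$ avoiding Hamming distance $n/2$ is known when $n/4$ is a prime power [6, 11]. Keevash and Long [12] and Kupavskii, Sagdeev and Zakharov [14] removed the arithmetic hypothesis at the cost of a constant factor in the exponent; see also [1]. For $n/2$-sets avoiding the intersection size $n/4$, with $n/4$ odd, the bound of [14] is $(1.915+o(1))^n$.

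Our first theorem says that, on the exponential scale, the best way to avoid an intersection size is to stay on one side of it.

**Theorem 1.** Let $\mathcal A\subseteq[n]^{(a)}$ and $\mathcal B\subseteq[n]^{(b)}$ be nonempty, with $|x\cap y|\ne\ell$ for all $x\in\mathcal A$, $y\in\mathcal B$, where $\ell$ is an integer. Then there are $I\subseteq[n]$ and integers $a_1,b_1$ such that
$$\mathcal A'=\{x\in[n]^{(a)}:|x\cap I|=a_1\},\qquad \mathcal B'=\{y\in[n]^{(b)}:|y\cap I|=b_1\}$$
satisfy $|\mathcal A'|\ge2^{-o(n)}|\mathcal A|$ and $|\mathcal B'|\ge2^{-o(n)}|\mathcal B|$, and the intersection sizes between $\mathcal A'$ and $\mathcal B'$ are either all greater than $\ell$ or all smaller than $\ell$. The $o(n)$ term is uniform in $a,b,\ell$.

**Corollary 2.**

1. Fix $0<\lambda\le1/2$. The maximum of $|\mathcal A||\mathcal B|$ over $\mathcal A,\mathcal B\subseteq2^{[n]}$ with no cross-intersection of size $\lfloor\lambda n\rfloor$ is
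$$2^{(\max\{2h((1-\lambda)/2),\;1+h(\lambda)\}+o(1))n}.$$
2. Fix $0<\lambda\le0.29$. The largest $\mathcal A\subseteq2^{[n]}$ with no intersection of size $\lfloor\lambda n\rfloor$ has size $2^{(h((1-\lambda)/2)+o(1))n}$. For $\lambda=1/4$ this is $(1.9378\ldots+o(1))^n$.
3. Let $d$ be even, with $d/n\to\delta\in[1/2,1)$. The largest subset of $\{0,1\}^n$ avoiding Hamming distance $d$ has size $2^{(h(\delta/2)+o(1))n}$. For $\delta=1/2$ this is $(1.7547\ldots+o(1))^n$.

### 1.2 Forbidden distances

The main geometric use of forbidden-intersection theorems has been to bound $\chi(\mathbb R^n)$, the least number of colours needed to colour $\mathbb R^n$ with no monochromatic pair at distance $1$. Frankl and Wilson [9] proved that it grows exponentially. For many years the best bases were $1.239$ from below (Raigorodskii [19]) and $3$ from above (Larman and Rogers [15]). The current bounds are
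$$(2+o(1))^n\le\chi(\mathbb R^n)\le(3\sqrt3/2+o(1))^n.$$
The lower bound is due to Davies [3]. He also proved $m_1(\mathbb R^n)\le(2+o(1))^{-n}$, where $m_1$ is the supremum of the upper densities of measurable sets avoiding distance $1$. The upper bound is due to Hoffman and to Davies; see [4].

For the sphere $S^n_R\subset\mathbb R^{n+1}$ of radius $R>1/2$, Rogers's covering theorem [20] gives $\chi(S_R^n)\le(2R+o(1))^n$. For $R>\sqrt3/2$, Bikeev, Voronov and Raigorodskii [2] obtained the strictly smaller base
$$\xi_R=\tfrac{3\sqrt3}2\left(1-\tfrac1{4R^2}\right).$$
Lower bounds from the polynomial method are discussed in [1, 2]. At $R=1/\sqrt2$, the proof of the double-cap conjecture [10] shows that Rogers's base is optimal for measurable colourings.

Define
$$\beta(R)=\begin{cases}2R,&1/2<R\le\sqrt3/2,\\[2pt] \sqrt{1-\frac1{2R^2}}+\sqrt{2-\frac1{2R^2}},&R\ge\sqrt3/2.\end{cases}$$

**Theorem 3.** Fix $R>1/2$. There are finite nonempty sets $V_n\subset\mathbb Q^n$, each on a sphere of radius at most $R$, such that every subset of $V_n$ avoiding distance $1$ has at most $(\beta(R)-o(1))^{-n}|V_n|$ points. Consequently:

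1. $\chi(\mathbb R^n)\ge\chi(\mathbb Q^n)\ge(1+\sqrt2-o(1))^n$ and $m_1(\mathbb R^n)\le(1+\sqrt2-o(1))^{-n}$.
2. $\chi(S^n_R)\ge(\beta(R)-o(1))^n$. In particular, $\chi(S^n_R)=(2R+o(1))^n$ for $1/2<R\le\sqrt3/2$.

Together with [2], this shows that $\sqrt3/2$ is exactly the radius beyond which colouring by caps stops being exponentially optimal. The curves $\beta(R)$ and $\xi_R$ are tangent there.

### 1.3 Method

The central result is Theorem 5, which finds a long interval of integers among the inner products of two sets of integer vectors. We reveal a random point of one set from left to right, and a random point of the other from right to left. With these opposite orders, the changes of inner product available in different blocks of coordinates can be added together. This gives Theorem 1 quickly.

For Theorem 3, we use Theorem 5 to turn one forbidden distance into a forbidden interval of distances. A separate isoperimetric argument (Theorem 9) handles a forbidden interval, however short.

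Several ingredients have precedents. Widening a forbidden value to an interval is the idea behind [8], and block-by-block arguments appear in [12, 14]. Lemma 4 is the standard entropy argument behind correlation rounding, as in [18]. Section 4 builds on the classical Blichfeldt–Rankin packing argument and on the use of the Brunn–Minkowski inequality for sets with block structure in [13].

Besides the inequalities of Chebyshev, Hoeffding and Pinsker, we use two standard facts (see [16]).

- **Blowing up.** Fix $C$. If $G\subseteq\Sigma^w$ has measure at least $w^{-C}$ under a product measure, then a random point is within Hamming distance $w^{3/5}$ of $G$ with probability $1-o(1)$, uniformly in $G$ and the measure.
- **Lévy's inequality.** If a subset of a sphere has the same measure as a cap of angular radius $r>0$, then its $\epsilon$-neighbourhood has at least the measure of a cap of radius $r+\epsilon$.

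## 2. The interval theorem

Fix a finite set $\Sigma\subset\mathbb Z$ with $|\Sigma|\ge2$, and put $w=\lfloor n^{1/4}\rfloor$. A *block partition* is obtained by ordering $[n]$ and cutting it into consecutive blocks $W_1,\dots,W_m$ of size $w$, the last possibly shorter. Write $W_{<j}$ for the union of the blocks before $W_j$, and $x_{<j}$ for the restriction of $x$ to it. The subscripts $>j$ and $\le j$ are used in the same way.

Let $X$ be a random vector in $\Sigma^n$ and let $i\in W_j$. The *backward prediction* of $X_i$ is its conditional law given $X_{>j}$. The *forward prediction* is its conditional law given $X_{<j}$. Put
$$\Delta^{\leftarrow}(X)=\sum_j\sum_{i\in W_j}H(X_i\mid X_{>j})-H(X),$$
and define $\Delta^{\rightarrow}(X)$ in the same way using $X_{<j}$.

**Lemma 4.** For a uniformly random ordering of $[n]$, both $\Delta^\leftarrow(X)$ and $\Delta^\rightarrow(X)$ are nonnegative and have expectation at most $w\log|\Sigma|$.

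*Proof.* Nonnegativity follows from the chain rule and subadditivity. Let $h_k$ be the average of $H(X_i\mid X_T)$ over $k$-sets $T$ and $i\notin T$. Then $h_k$ is nonincreasing, and $\sum_{k=0}^{n-1}h_k=H(X)$. A block of size $w'$ revealed after $k$ other coordinates contributes
$$w'h_k-(h_k+\dots+h_{k+w'-1})\le w(h_k-h_{k+w'-1})$$
to the expectation. These bounds sum to at most $wh_0$. ∎

For laws $P,Q$ on $\Sigma$, write $\bar P,\bar Q$ for their means. Let $c^-(P,Q)$ and $c^+(P,Q)$ be the minimum and maximum of $\mathbb E[UV]$ over all couplings of $U\sim P$ and $V\sim Q$. Call $P$ *$\varepsilon$-aperiodic* if the differences of its *heavy set* $\{a:P(a)\ge\varepsilon\}$ generate $\mathbb Z$.

**Theorem 5.** Fix $\Sigma$ and $\varepsilon,\zeta>0$. Let $X,Y$ be independent random vectors in $\Sigma^n$, and take a block partition with $\Delta^\leftarrow(X),\Delta^\rightarrow(Y)\le\sqrt n$. Let $P_i$ be the backward predictions for $X$, let $Q_i$ be the forward predictions for $Y$, and let $A$ be the support of $X$. With probability $1-o(1)$, both of the following hold.

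**(a)** The quantities $\langle X,Y\rangle-\sum_i\bar P_i\bar Q_i$, $\sum_i(X_i-\bar P_i)$ and $\sum_i(Y_i-\bar Q_i)$ have absolute value at most $n^{2/3}$.

**(b)** If $P_i$ and $Q_i$ are both $\varepsilon$-aperiodic for at least $\varepsilon n$ indices $i$, then every integer in
$$\Big[\sum_i c^-(P_i,Q_i)+\zeta n,\ \sum_i c^+(P_i,Q_i)-\zeta n\Big]$$
equals $\langle x,Y\rangle$ for some $x\in A$.

The $o(1)$ term depends only on $\Sigma,\varepsilon,\zeta$.

### 2.1 One block

Let $P=\bigotimes P_i$ and $Q=\bigotimes Q_i$ be product measures on $\Sigma^w$. Call $T\subseteq\mathbb R$ a *move with error $\pi$* if, for every $G\subseteq\Sigma^w$,
$$(P\otimes Q)\{(u,v):u\in G,\text{ and no }u'\in G\text{ has }\langle u'-u,v\rangle\in T\}\le\pi.$$
Put $\kappa_i^+=c^+(P_i,Q_i)-\bar P_i\bar Q_i$ and $\kappa_i^-=\bar P_i\bar Q_i-c^-(P_i,Q_i)$. Both are nonnegative.

**Lemma 6.** Fix $\Sigma$, $\varepsilon'>0$ and a positive integer $C$. For large $w$, the following are moves with error $w^{-C}$.

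- *Coarse moves:* $T^+=[\sum\kappa_i^+-2w^{2/3},\infty)$ and $T^-=(-\infty,-\sum\kappa_i^-+2w^{2/3}]$.
- *Fine moves:* the singleton $\{(a'-a)(b'-b)\}$, whenever $a\ne a'$, $b\ne b'$, and at least $\varepsilon'w$ indices satisfy $P_i(a),P_i(a'),Q_i(b),Q_i(b')\ge\varepsilon'$.

*Proof. Coarse moves.* We treat $T^+$; the proof for $T^-$ is symmetric. We may assume $P(G)>w^{-C}$. Put $c=\sum c^+(P_i,Q_i)$ and
$$B=\Big\{v:\max_{u'\in G}\langle u',v\rangle<c-w^{2/3}\Big\}.$$

Suppose $Q(B)\ge w^{-C-1}$. Sample $(U_i,V_i)$ independently for each $i$ from a maximizing coupling. With probability $1-o(1)$, the vector $U$ is within Hamming distance $w^{3/5}$ of $G$, the vector $V$ is within that distance of $B$, and $\langle U,V\rangle\ge c-w^{3/5}$. So some $u'\in G$ and $v\in B$ have $\langle u',v\rangle\ge c-O(w^{3/5})$. This contradicts the definition of $B$.

Thus $Q(B)<w^{-C-1}$. By Hoeffding's inequality, $\langle u,v\rangle\le\sum\bar P_i\bar Q_i+w^{2/3}$ outside a set of $P\otimes Q$-measure $e^{-\Omega(w^{1/3})}$. When this inequality holds and $v\notin B$, the required $u'$ exists.

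*Fine moves.* Among the given indices, choose $\lfloor\sqrt w\rfloor$ disjoint groups of size $\lfloor\varepsilon'\sqrt w\rfloor$. Put $k=2C+4$. A *partner* of $u\in G$ in a group $I$ is a point $u'\in G$ obtained from $u$ by changing $l$ entries in $I$ from $a$ to $a'$, and $l$ other entries in $I$ from $a'$ to $a$, for some $1\le l\le k$.

Fix $I$. Outside a set of $P$-measure $e^{-\Omega(\sqrt w)}$, the vector $u$ has at least $\varepsilon'|I|/2$ entries in $I$ equal to $a$. For such $u$, let $N(u)$ be the set of vectors obtained by changing exactly $k$ of these entries to $a'$. Then $P(N(u))\ge\Omega(w^{k/2})P(u)$.

If $u,u'\in G$ are distinct and $N(u)\cap N(u')\ne\emptyset$, they are partners. So the sets $N(u)$ for partnerless $u\in G$ are disjoint, and the partnerless points have measure $O(w^{-k/2})$. Summing over groups, the points of $G$ that lack a partner in some group have measure $o(w^{-C})$.

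Now suppose $u$ has a partner in every group, and fix one partner $u'$ in each. Consider the event that $v$ equals $b'$ at one specified coordinate changed from $a$ to $a'$, and equals $b$ at the other $2l-1$ changed coordinates. It has probability at least $(\varepsilon')^{2k}$. Since $\sum_i(u_i'-u_i)=0$, it implies
$$\langle u'-u,v\rangle=(a'-a)(b'-b).$$
These events are independent for different groups, so all of them fail with probability $e^{-\Omega(\sqrt w)}$. ∎

### 2.2 Proof of Theorem 5

For (a), write
$$\langle X,Y\rangle-\sum\bar P_i\bar Q_i=\sum(X_i-\bar P_i)Y_i+\sum\bar P_i(Y_i-\bar Q_i).$$
Given $Y$, the block sums in the first term are martingale differences in backward order. Given $X$, those in the second term are martingale differences in forward order. Each block sum is $O(w)$, so both terms have second moment $O(nw)=o(n^{4/3})$. Chebyshev's inequality applies, and the other two quantities are handled in the same way.

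We prove (b) in three steps. Put $\Gamma=4\max_{a\in\Sigma}a^2$ and $\varepsilon'=\varepsilon4^{-|\Sigma|}/3$.

**Step 1: most blocks are dominated by product measures.** Call $W_j$ *regular* if all of the following hold:

- $|W_j|=w$;
- the conditional probability of the observed $X_{W_j}$ given $X_{>j}$ is at most $8\prod_{i\in W_j}P_i(X_i)$;
- the conditional probability of the observed $Y_{W_j}$ given $Y_{<j}$ is at most $8\prod_{i\in W_j}Q_i(Y_i)$.

The function $z\log z-z+1$ is nonnegative, and is at least $z$ for $z\ge8$. Hence any laws $\mu,\nu$ satisfy
$$\mu\{u:\mu(u)>8\nu(u)\}\le D_{\rm KL}(\mu\|\nu).$$
Apply this to the conditional law of each block and the product of its marginals. The expected divergences sum to $\Delta^\leftarrow(X)$ for $X$, and to $\Delta^\rightarrow(Y)$ for $Y$. So the expected number of irregular blocks is at most $2\sqrt n+1$. With probability $1-o(1)$, they cover at most $n^{4/5}$ indices.

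**Step 2: moves in different blocks can be added.** Define
$$\Lambda_j=\Big\{\sum_{i\in W_{\le j}}(x_i-X_i)Y_i:\ x\in A,\ x_{>j}=X_{>j}\Big\}.$$
Then $\{0\}=\Lambda_0\subseteq\Lambda_1\subseteq\dots\subseteq\Lambda_m=\{\langle x-X,Y\rangle:x\in A\}$.

A *pattern with centre $z\in\mathbb Z$* is a set
$$\Big\{z+\sum_{d=1}^{\Gamma}d\,l_d:\ l_d\in\mathbb Z,\ |l_d|\le k_d\Big\},$$
where $k_1,\dots,k_\Gamma\in\{0,\dots,n\}$. Only $O(n^{\Gamma+1})$ patterns lie in $[-\Gamma n,\Gamma n]$. Fix $C$ so that $w^{-C}\le n^{-\Gamma-3}$ for large $n$.

*Claim.* With probability $1-o(1)$, the following holds for every regular block $W_j$, every move $T$ that Lemma 6 supplies for $(P_i,Q_i)_{i\in W_j}$, and every pattern $S\subseteq\Lambda_{j-1}$:
$$S+e\subseteq\Lambda_j\quad\text{for some integer }e\in T\text{ with }|e|\le\Gamma w.\tag{1}$$

To prove this, fix $j$ and condition on $X_{>j}$ and $Y_{<j}$. This determines the predictions in $W_j$, and hence the list of $O(1)$ moves. The vectors $X_{W_j}$ and $Y_{W_j}$ remain independent. For a pattern $S'$, let $G(S')$ be the set of $u\in\Sigma^{W_j}$ such that
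$$S'\subseteq\Big\{\sum_{i\in W_{<j}}x_iY_i:\ x\in A,\ x_{W_j}=u,\ x_{>j}=X_{>j}\Big\}.$$
The set $G(S')$ is also determined by the conditioning. This is where the opposite orders are needed.

On outcomes for which $W_j$ is regular, the conditional law of $(X_{W_j},Y_{W_j})$ is at most $64\,P\otimes Q$. Therefore, for each $S'$ and $T$, the following event has probability at most $64w^{-C}$: the block is regular, $X_{W_j}\in G(S')$, and no $u'\in G(S')$ has $\langle u'-X_{W_j},Y_{W_j}\rangle\in T$. Only patterns inside $[-\Gamma n,\Gamma n]$ can have $G(S')\ne\emptyset$. By a union bound over $j,S',T$, with probability $1-o(1)$ none of these events occurs.

In that case, let $S\subseteq\Lambda_{j-1}$ be a pattern and put $S'=S+\sum_{i\in W_{<j}}X_iY_i$. Then $X_{W_j}\in G(S')$. So some $u'\in G(S')$ has $e=\langle u'-X_{W_j},Y_{W_j}\rangle\in T$. The definition of $G(S')$ gives $S+e\subseteq\Lambda_j$, proving the claim.

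**Step 3: reaching the target.** Fix an outcome satisfying (a), the conclusions of Steps 1 and 2, and the hypothesis of (b). By pigeonhole, there are $E,E'\subseteq\Sigma$, each with differences generating $\mathbb Z$, that are the heavy sets of $P_i,Q_i$ for at least $3\varepsilon'n$ indices. Call a regular block *rich* if it contains at least $\varepsilon'w$ of these indices. There are at least $\varepsilon'n/w$ rich blocks.

Write $1=d_1+\dots+d_r$, where $r=O_\Sigma(1)$ and each $d_l$ is a nonzero product $(a'-a)(b'-b)$ with $a,a'\in E$ and $b,b'\in E'$. Both $\{d_l\}$ and $\{-d_l\}$ are fine moves in every rich block. Reserve $\Gamma w$ rich blocks for each $l$, all distinct. This is possible because $w^2=o(n)$, and the reserved blocks cover $o(n)$ indices.

Let $\ell$ be an integer in the interval in (b), and put $e_*=\ell-\langle X,Y\rangle$. Suppose $e_*\ge0$; the other case is symmetric, using $T^-$. By (a),
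$$e_*\le\sum_i\kappa_i^+-\zeta n+n^{2/3}.\tag{2}$$

Start with $S=\{0\}$ and pass through $j=1,\dots,m$, maintaining a pattern $S\subseteq\Lambda_j$ with centre $z$.

- In a block reserved for $d_l$, use (1) to replace $S$ by $S+\{-d_l,0,d_l\}$. The centre is unchanged.
- In any other regular block, if $z<e_*$, use (1) to replace $S$ by $S+e$ with $e\in T^+$.
- In all other cases, leave $S$ unchanged.

If $z$ never reached $e_*$, a coarse move would be used in every unreserved regular block. The final centre would then be at least $\sum_i\kappa_i^+-o(n)$, which exceeds $e_*$ by (2). Hence $z$ does reach $e_*$, and the final centre satisfies $0\le z-e_*\le\Gamma w$.

The final pattern contains $z+k(d_1+\dots+d_r)=z+k$ for every integer $|k|\le\Gamma w$. Thus $e_*\in\Lambda_m$, as required. ∎

## 3. Set families

For $p,q\in[0,1]^n$, put
$$L(p,q)=\sum_i(p_i+q_i-1)_+,\qquad U(p,q)=\sum_i\min(p_i,q_i).$$

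**Proposition 7.** Fix $0<\zeta<1$ and let $n$ be large. For any nonempty $\mathcal A,\mathcal B\subseteq2^{[n]}$ there are $p,q\in[0,1]^n$ such that
$$\sum h(p_i)\ge\log_2|\mathcal A|-\zeta n,\qquad\sum h(q_i)\ge\log_2|\mathcal B|-\zeta n,\tag{3}$$
and every integer in $[L(p,q)+\zeta n,\,U(p,q)-\zeta n]$ is an intersection size between $\mathcal A$ and $\mathcal B$. If $\mathcal A\subseteq[n]^{(a)}$ and $\mathcal B\subseteq[n]^{(b)}$, we may also require $|\sum p_i-a|\le\zeta n$ and $|\sum q_i-b|\le\zeta n$.

*Proof.* Let $X,Y$ be independent and uniform on $\mathcal A,\mathcal B$. Lemma 4 and Markov's inequality give a block partition to which Theorem 5 applies. Put $p_i=P_i(1)$ and $q_i=Q_i(1)$.

The sum $\sum h(p_i)$ lies in $[0,n]$ and has expectation at least $\log_2|\mathcal A|$. So the first inequality in (3) holds with probability at least $\zeta$. The same is true of the second, and by independence both hold with probability at least $\zeta^2$. Choose such an outcome that also satisfies Theorem 5 with $\varepsilon=\zeta$. Part (a) gives the assertion about $\sum p_i$ and $\sum q_i$.

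Here $\sum c^-(P_i,Q_i)=L$ and $\sum c^+(P_i,Q_i)=U$. If the stated interval is nonempty, then
$$\sum_i\min(p_i,q_i,1-p_i,1-q_i)=U-L\ge2\zeta n.$$
At least $\zeta n$ of these minima are therefore at least $\zeta$. At those indices both predictions are $\zeta$-aperiodic, so part (b) applies. ∎

*Proof of Theorem 1.* Put $\ell_-=\max(0,a+b-n)$ and $\ell_+=\min(a,b)$. If $\ell\notin[\ell_-,\ell_+]$, take the full layers. Otherwise $\ell_-<\ell_+$, since the families are nonempty and avoid $\ell$.

Take $p,q$ from Proposition 7. One of the following holds:

- $L\ge\ell-2\zeta n$ and $\ell<\ell_+$;
- $U\le\ell+\zeta n$ and $\ell>\ell_-$.

For $\ell_-<\ell<\ell_+$ this follows from the proposition. For $\ell=\ell_-$ the first alternative is automatic, and for $\ell=\ell_+$ the second is.

Complementing the members of $\mathcal B$ replaces $b,\ell,q$ by $n-b,a-\ell,1-q$. Since $L(p,1-q)=\sum p_i-U(p,q)$, this turns the second alternative into the first. So assume the first.

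Let $I=\{i:p_i+q_i>1\}$. Choose integers $0\le a_1\le|I|$ and $0\le a_2\le n-|I|$ with sum $a$, within $O(\zeta n)$ of $\sum_{i\in I}p_i$ and $\sum_{i\notin I}p_i$ respectively. Choose $b_1,b_2$ similarly. Then
$$g:=a_1+b_1-|I|\ge\ell-O(\zeta n).$$

While $g\le\ell$, we can increase $g$ by one as follows. If $a_1<|I|$ and $a_2>0$, transfer one unit from $a_2$ to $a_1$. Otherwise do the same for $b_2,b_1$ if possible. If neither is possible, then, since $g<\min(a,b)$, only two cases remain.

- We have $a_1=b_1=|I|$ and $a_2,b_2>0$. Add a point to $I$ and make both transfers.
- We have $a_2=b_2=0$ and $a_1,b_1<|I|$. Remove a point from $I$.

After $O(\zeta n)$ steps we have $g>\ell$. Every intersection between the resulting families $\mathcal A'$ and $\mathcal B'$ has size at least $g$.

By concavity of $h$ and uniform continuity of $(u,v)\mapsto u\,h(v/u)$ on $0\le v\le u\le1$,
$$\log_2|\mathcal A'|=\log_2\left[\binom{|I|}{a_1}\binom{n-|I|}{a_2}\right]\ge\sum h(p_i)-f(\zeta)n-O(\log n),$$
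where $f(\zeta)\to0$ as $\zeta\to0$. The same holds for $\mathcal B'$. Apply (3) and let $\zeta\to0$. ∎

*Proof of Corollary 2.* For part 1, the lower bounds come from two constructions. In the first, both families consist of all sets of size greater than $(1+\lambda)n/2$. In the second, one family is $2^{[n]}$ and the other consists of all sets of size less than $\lfloor\lambda n\rfloor$.

For the upper bound, Proposition 7 gives $L\ge\lambda n-o(n)$ or $U\le\lambda n+o(n)$. Use, respectively,
$$h(p_i)+h(q_i)\le2h\Big(\frac{1+(p_i+q_i-1)_+}2\Big),\qquad h(p_i)+h(q_i)\le1+h(\min(p_i,q_i)),$$
followed by Jensen's inequality and (3).

For part 2, take $\mathcal B=\mathcal A$. We have $1+h(0.29)<1.87<2h(0.355)$. By monotonicity, the first term in the maximum dominates for all $\lambda\le0.29$, and it is attained by equal families. If the restriction is imposed only on distinct members, first discard the sets of size exactly $\lfloor\lambda n\rfloor$. There are at most $2^{h(\lambda)n}$ of these, which is negligible.

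For part 3, a Hamming ball of radius $d/2-1$ gives the lower bound. For the upper bound, pass to the most popular layer $k$. There the intersection size $k-d/2$ is forbidden. Proposition 7 gives
$$\sum(1-|p_i+q_i-1|)\le d+o(n)\qquad\text{or}\qquad\sum|p_i-q_i|\ge d-o(n),$$
because these sums equal $\sum(p_i+q_i)-2L$ and $\sum(p_i+q_i)-2U$. By concavity and symmetry, $h(p_i)+h(q_i)$ is at most both $2h((1-|p_i+q_i-1|)/2)$ and $2h((1-|p_i-q_i|)/2)$. Jensen's inequality bounds the exponent by
$$\max\{h(\delta/2),h((1-\delta)/2)\}=h(\delta/2).\qquad∎$$

## 4. Sets whose inner products avoid an interval

For a finite nonempty set $E$ in the unit ball of $\mathbb R^n$, write $\bar E$ for its mean. Call $E$ *$\tau$-centred* if, for every $|v|\le1$, at least half of the points $x\in E$ satisfy $|\langle x-\bar E,v\rangle|\le\tau$.

If $E,E'$ are $\tau$-centred, then
$$|\langle x,x'\rangle-\langle\bar E,\bar E'\rangle|\le2\tau\quad\text{for at least a quarter of the pairs }(x,x')\in E\times E'.\tag{4}$$
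To see this, choose $x$ using $v=\bar E'$, and then choose $x'$ using $v=x$.

**Lemma 8.** For $0<\tau<1$ there is $c(\tau)>0$, independent of $n$, such that every finite nonempty set $S$ in the unit ball has a $\tau$-centred subset of size at least $c(\tau)|S|$.

*Proof.* The variance of $S$, meaning the average of $|x-\bar S|^2$, is at most $1$. If $S$ is not $\tau$-centred, then for some $|v|\le1$ the set $S_1=\{x\in S:\langle x-\bar S,v\rangle>\tau\}$ has proportion greater than $1/4$. The function $\langle x-\bar S,v\rangle$ has mean zero and is at least $-2$, so $S\setminus S_1$ has proportion at least $\tau/8$.

Since $|\bar S_1-\bar S|>\tau$, the variance decomposition shows that one of these two parts has variance at least $\tau^2/4$ below that of $S$. Pass to that part and repeat. The process stops within $4/\tau^2$ steps. ∎

Let $\sigma$ be normalized measure on the unit sphere $S^{n-1}$, and let $\operatorname{cap}(r)$ be the measure of a cap of angular radius $r$. It is proportional to $\int_0^r\sin^{n-2}u\,du$, which gives three standard properties:

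- $\operatorname{cap}$ is log-concave on $(0,\pi]$;
- $\operatorname{cap}(r+u)\le(1+u/r)^n\operatorname{cap}(r)$ for $0<r\le r+u\le\pi$;
- $\operatorname{cap}(r)^{1/n}\to\sin r$ for fixed $0<r\le\pi/2$.

For a subset $F$ of the unit ball, define
$$F^\varphi=\{y\in S^{n-1}:\langle x,y\rangle\ge\cos\varphi\text{ for some }x\in F\}.$$
For $F\subseteq S^{n-1}$ this is the usual neighbourhood. In general, $(F^\varphi)^\epsilon\subseteq F^{\varphi+\epsilon}$ when $\varphi+\epsilon\le\pi$. This follows from the triangle inequality on $S^n$ after lifting $x$ to $(x,\sqrt{1-|x|^2})$.

For $t\in(-1,1)$, define angles $\theta,\psi\in(0,\pi/2)$ by
$$\sin^2\theta=\frac{1-t}2,\qquad\psi=\min\Big\{\frac\pi2-\theta,\ \arccos\sqrt{t_+}\Big\}.$$
The first term gives the minimum exactly when $t\le1/3$. Hence
$$\frac{\sin(\theta+\psi)}{\sin\theta}=\begin{cases}\sqrt{2/(1-t)},&t\le1/3,\\ \sqrt t+\sqrt{1+t},&t\ge1/3.\end{cases}\tag{5}$$
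For $t=1-1/(2R^2)$, this is $\beta(R)$.

**Theorem 9.** Fix $t\in(-1,1)$, $\eta\in(0,1)$ and $0<\delta<\psi$. Let $F$ be a finite subset of the unit ball of $\mathbb R^n$ such that $|\langle x,x'\rangle-t|\ge\eta$ for all $x,x'\in F$, including $x=x'$. Then, uniformly in $F$,
$$\sigma(F^\delta)\le\Big(\frac{\sin(\theta+\delta)}{\sin(\theta+\psi)}+o(1)\Big)^n.$$

The base does not depend on $\eta$. This is essential, because in our application $\eta$ is far smaller than $\delta$.

*Proof.* **Step 1: a hierarchy of means.** Choose an integer $J>16/\eta^2$, and put $\tau=\eta/(4J)$ and $N=\lceil2/c(\tau)\rceil$. Call a set *separated* if its distinct points are at distance at least $\eta/2$.

Let $F_0=F$. Let $F_{j+1}$ be the set of means of separated $\tau$-centred subsets of $F_j$ having at least two points. These finite sets have four properties.

(i) For $j\le J$, all inner products within $F_j$ differ from $t$ by at least $\eta/2$. Indeed, by (4), each step loses at most $2\tau$.

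(ii) $F_J=\emptyset$. A separated set with at least two points has variance at least $\eta^2/16$, so the maximum squared norm drops by at least this much at each step.

(iii) The convex hull of any $N$ separated points of $F_j$ meets $F_{j+1}$. This follows from Lemma 8.

(iv) $F_j^\varphi\subseteq F^\varphi$, because $F_j$ lies in the convex hull of $F$.

**Step 2: expansion at one level.** We claim that for $j<J$ and $\varphi,\epsilon>0$ with $\varphi+2\epsilon<\psi$,
$$\sigma(F_j^\varphi)\le\sigma(F_{j+1}^{\varphi+2\epsilon})+N\,\frac{\operatorname{cap}(\theta+\varphi)}{\operatorname{cap}(\theta+\varphi+\epsilon)}\,\sigma(F^{\varphi+\epsilon}).\tag{6}$$

Only points $x\in F_j$ with $|x|\ge\cos\varphi$ contribute to $F_j^\varphi$. These points satisfy $\langle x,x\rangle>t$. Join two of them if their distance is less than $\eta/2$, and let $C$ be a connected component of this graph.

For $x\in C$, the function $\langle x,\cdot\rangle$ exceeds $t$ at $x$ and changes by less than $\eta/2$ along each edge. By (i), it exceeds $t$ throughout $C$. Therefore $C$ has diameter less than $\sqrt{2-2t}=2\sin\theta$. It follows that $C^{\pi/2-\theta}$ contains no antipodal pair, so its measure is at most $1/2$.

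Put $E_C=C^\varphi\setminus F_{j+1}^{\varphi+2\epsilon}$. Its $(\pi/2-\theta-\varphi)$-neighbourhood lies in $C^{\pi/2-\theta}$. Lévy's inequality thus gives $\sigma(E_C)\le\operatorname{cap}(\theta+\varphi)$. Applying Lévy's inequality again, together with log-concavity, gives
$$\sigma(E_C)\le\frac{\operatorname{cap}(\theta+\varphi)}{\operatorname{cap}(\theta+\varphi+\epsilon)}\,\sigma(E_C^\epsilon).\tag{7}$$

The set $E_C^\epsilon$ lies in $C^{\varphi+\epsilon}$ and is disjoint from $F_{j+1}^{\varphi+\epsilon}$. Suppose a point $y$ belonged to $N$ of the sets $E_C^\epsilon$. Then the half-space $\{x:\langle x,y\rangle\ge\cos(\varphi+\epsilon)\}$ would contain points of $N$ different components. These points are separated, so by (iii) the half-space would meet $F_{j+1}$. This contradicts $y\notin F_{j+1}^{\varphi+\epsilon}$.

Using (iv), we get $\sum_C\sigma(E_C^\epsilon)\le N\sigma(F^{\varphi+\epsilon})$. Summing (7) proves (6).

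**Step 3: iteration.** Fix a small $\gamma\in(0,1/2)$ with $\delta+4\gamma<\psi$, and put
$$\rho(\varphi)=\frac{\sigma(F^\varphi)}{\operatorname{cap}(\theta+\varphi)}.$$
Suppose $\varphi+4\gamma<\psi$. Set $\varphi_0=\varphi$, and for $0\le j<J$ set
$$\epsilon_j=\gamma^{J-j},\qquad\varphi_{j+1}=\varphi_j+2\epsilon_j.$$
Then $\varphi_j-\varphi\le4\gamma\epsilon_j$ for $j<J$, and $\varphi_J\le\varphi+4\gamma$.

Apply (6) at each level with the parameters $(\varphi_j,\epsilon_j)$. By (ii),
$$\sigma(F^\varphi)\le N\sum_{j<J}\operatorname{cap}(\theta+\varphi_j)\,\rho(\varphi_j+\epsilon_j).$$
Take the largest term, and put $\varphi'=\varphi_j+\epsilon_j$. Then $\gamma^J\le\varphi'-\varphi\le4\gamma$, and
$$\rho(\varphi)\le NJ\,\frac{\operatorname{cap}(\theta+\varphi_j)}{\operatorname{cap}(\theta+\varphi)}\,\rho(\varphi')\le NJ\,e^{4\gamma(\varphi'-\varphi)n/\theta}\rho(\varphi').$$

Iterate this from $\varphi=\delta$. Within $2\gamma^{-J}$ steps we reach an angle in $[\psi-4\gamma,\psi)$. Since $\sigma\le1$, we obtain
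$$\sigma(F^\delta)\le(NJ)^{2\gamma^{-J}}e^{8\gamma n/\theta}\,\frac{\operatorname{cap}(\theta+\delta)}{\operatorname{cap}(\theta+\psi-4\gamma)}.$$
Take $n$th roots, let $n\to\infty$, and then let $\gamma\to0$. ∎

## 5. Proof of Theorem 3

### 5.1 Removing arithmetic obstructions

A dense set of lattice points need not have aperiodic predictions. We show that aperiodicity appears after passing to cosets of a suitable sublattice.

Let $S\subset\mathbb Z^n$ be finite, and fix a positive integer $q$ and a block partition. For $x\in S$, consider the random vector $U=\lfloor X/q\rfloor$, taken coordinatewise, where $X$ is uniform on $\{x'\in S:x'\equiv x\pmod q\}$. Call $x$ *$\varepsilon$-good in $S$* if both of the following hold:

- $\Delta^\leftarrow(U),\Delta^\rightarrow(U)\le\sqrt n$;
- at the outcome $U=\lfloor x/q\rfloor$, at least $2n/3$ of the backward predictions and at least $2n/3$ of the forward predictions are $\varepsilon$-aperiodic.

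Goodness is unchanged when $S$ and $x$ are translated by a vector in $q\mathbb Z^n$.

**Lemma 10.** There are absolute integer constants $K,J_0\ge2$ such that the following holds with $M=K^{J_0}$ and $\varepsilon=1/(4M)$. Let $n$ be large, and let $S\subseteq\{0,\dots,M-1\}^n$ have $|S|\ge(M/4)^n$. Choose $q\in\{1,K,\dots,K^{J_0-1}\}$, an ordering of $[n]$, and $X\in S$ independently and uniformly. Then $X$ is $\varepsilon$-good with probability at least $3/4$.

*Proof.* The *deficiency* of a law on a set of size $k$ is $\log k$ minus its entropy. Equivalently, it is the divergence from the uniform law.

*A criterion for aperiodicity.* Let $P$ be a law on $\{0,\dots,M'-1\}$, where $K\mid M'$ and $M'\le M$. Suppose that
$$P\text{ has deficiency at most }200,\qquad P\bmod K\text{ has deficiency at most }\frac1{2K^2}.\tag{8}$$
By Pinsker's inequality, every residue class modulo $K$ has mass at least $1/(2K)$. So every class meets the heavy set $E$ of $P$. In particular, the greatest common divisor $g$ of the differences of $E$ is coprime to $K$.

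Also $P(E)\ge3/4$ and $|E|\le2M'/g$. The deficiency of $P$ is therefore at least $\frac34\log(g/2)-\log2$. Hence $g\le g_0$ for an absolute integer $g_0\ge2$. Take $K=g_0!$. Then $g=1$, so (8) implies that $P$ is $\varepsilon$-aperiodic. Take $J_0=40000K^2$.

*The criterion usually holds.* Fix one of the two directions, and choose a uniformly random index $i$. Let $T$ be the union of the blocks revealed before the block containing $i$. The relevant prediction is the law of $\lfloor X_i/q\rfloor$ given $X\bmod q$ and $X_T$.

We have
$$H(X\mid X\bmod q)\ge n\log(M/q)-n\log4.$$
By the chain rule and subadditivity, the expected deficiency of the prediction is at most $\log4$. So the first condition in (8) fails with probability at most $0.01$.

For the second condition, let $X_{i,j}=\lfloor X_i/K^j\rfloor\bmod K$. For each fixed $T$, reveal these digits in increasing order of $j$. The chain rule and subadditivity give
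$$\sum_{j<J_0}\sum_{i\notin T}\big[\log K-H(X_{i,j}\mid X\bmod K^j,X_T)\big]\le(n-|T|)\log M-H(X\mid X_T)\le n\log4.$$
Given $T$, the index $i$ is uniform outside $T$. Thus, when $|T|\le0.99n$, the expected deficiency modulo $K$ is at most $200/J_0$. By Markov's inequality, the second condition then fails with probability at most $0.01$. The event $|T|>0.99n$ also has probability at most $0.01$.

So a random prediction fails to be aperiodic with probability at most $0.03$. The probability that more than $n/3$ predictions fail in at least one direction is therefore at most $0.18$. By Lemma 4, the conditions on $\Delta^\leftarrow$ and $\Delta^\rightarrow$ fail with probability $o(1)$. ∎

### 5.2 The point set

Keep $M$ and $\varepsilon$ from Lemma 10. Put $t=1-1/(2R^2)$, let $\theta,\psi$ be as in Section 4, and fix $0<\delta<\min(\psi,1/20)$.

Choose a finitely supported law $\nu$ on $\mathbb Z$ whose second moment $s^2$ and entropy satisfy
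$$s\ge2M/\delta,\qquad H(\nu)\ge\tfrac12\log(2\pi es^2)-\delta.$$
Such a law exists. Round a centred Gaussian of large variance $s_0^2$ to the nearest integer. By Jensen's inequality its entropy is at least $\frac12\log(2\pi es_0^2)$, and its root mean square is within $1/2$ of $s_0$. Truncating far enough out changes both quantities arbitrarily little.

Fix multiplicities $n\nu(a)+O(1)$ summing to $n$, one for each $a$ in the support of $\nu$. Let $V\subset\mathbb Z^n$ consist of all vectors with these multiplicities. Then $|V|=e^{nH(\nu)-o(n)}$, and all points of $V$ have the same norm $r=(s+o(1))\sqrt n$. For every $q$, the norm of $\lfloor x/q\rfloor$ is also constant on $V$.

Let $D$ be the least integer of the form $(2Mk)^2$, with $k$ a positive integer, that is at least $r^2/R^2$. Then $V/\sqrt D$ is a set of rational points on a sphere of radius at most $R$, and
$$t_n:=1-\frac D{2r^2}\to t.$$

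Let $A\subseteq V$ contain no pair at squared distance $D$. We will show that
$$\frac{|A|}{|V|}\le\Big(e^{3\delta}\,\frac{\sin(\theta+\delta)}{\sin(\theta+\psi)}+o(1)\Big)^n.\tag{9}$$
Since $\beta(R)<3$, we may assume $|A|\ge3^{-n}|V|$.

### 5.3 Selecting cells

Partition $\mathbb R^n$ into *cells* $Mz+[0,M)^n$, with $z\in\mathbb Z^n$. Every cell meeting $V$ lies in the ball $\mathbb B$ of radius $(1+\delta)s\sqrt n$ about the origin, and
$$\operatorname{vol}\mathbb B\le(1+\delta)^n(2\pi es^2)^{n/2}\le e^{3\delta n}|V|.\tag{10}$$
Discard the cells containing fewer than $(M/4)^n$ points of $A$. This loses at most $4^{-n}e^{3\delta n}|V|=o(|A|)$ points.

Apply Lemma 10 to the part of $A$ in each remaining cell, and average over the cells. We obtain one divisor $q$ of $M$ and one block partition for which at least three quarters of the remaining points are $\varepsilon$-good in their cells.

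A *class* is the set of remaining points in a given cell with a given residue vector modulo $q$. Call a nonempty class *good* if at least half of its points are $\varepsilon$-good. Good classes contain at least half of the remaining points, and hence at least $|A|/4$ points.

There are $q^n$ residue vectors, and each class has at most $(M/q)^n$ points. So there is a collection $\mathcal S$ of good classes, all with the same residue vector and therefore in distinct cells, such that
$$|\mathcal S|\ge\frac{|A|}{4M^n}.\tag{11}$$

Put $\eta=\varepsilon^2/(8s^2)$ and $\tau=\eta/4$. For each $S\in\mathcal S$, apply Lemma 8 to its $\varepsilon$-good points, scaled by $1/r$. Let $f_S$ be the mean of the resulting $\tau$-centred set, and put $F=\{f_S:S\in\mathcal S\}$.

### 5.4 The inner products of the means avoid an interval

We claim that
$$|\langle f_S,f_{S'}\rangle-t|\ge\eta\qquad\text{for all }S,S'\in\mathcal S,\text{ including }S=S'.\tag{12}$$

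Choose $x\in S$ and $y\in S'$ independently and uniformly. By (4), with probability at least $c(\tau)^2/16$, both points are $\varepsilon$-good and
$$\big|\langle x,y\rangle/r^2-\langle f_S,f_{S'}\rangle\big|\le2\tau.\tag{13}$$

The vectors $X=\lfloor x/q\rfloor$ and $Y=\lfloor y/q\rfloor$ have entries in a finite alphabet independent of $n$. They satisfy the hypothesis of Theorem 5, since the classes are good. Apply that theorem with $\zeta=\varepsilon^2/20$. For large $n$, we can fix $\varepsilon$-good points $x,y$ satisfying (13) and the conclusions of Theorem 5.

At least $n/3$ indices have both $P_i$ and $Q_i$ $\varepsilon$-aperiodic. At such an index, choose heavy values $a<a'$ for $P_i$ and $b<b'$ for $Q_i$. In the product coupling, we can move mass $\varepsilon^2$ from each of $(a,b')$ and $(a',b)$ to each of $(a,b)$ and $(a',b')$, or the reverse. This preserves the marginals, so $\kappa_i^+,\kappa_i^-\ge\varepsilon^2$.

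By Theorem 5(a) and (b), every integer within $\varepsilon^2n/4$ of $\langle X,Y\rangle$ therefore equals $\langle\lfloor x'/q\rfloor,Y\rangle$ for some $x'\in S$.

Let $N_q$ be the common value of $|\lfloor x'/q\rfloor|^2$ on $V$. Since $S$ and $S'$ have the same residue vector, every $x'\in S$ satisfies
$$|x'-y|^2=2q^2\big(N_q-\langle\lfloor x'/q\rfloor,Y\rangle\big).$$
The number $N_q-D/(2q^2)$ is an integer, and it cannot occur as this inner product. Hence
$$\big||x-y|^2-D\big|>\varepsilon^2n/2.$$
Equivalently,
$$\big|\langle x,y\rangle/r^2-t_n\big|>\frac{\varepsilon^2n}{4r^2}=2\eta+o(1).$$
Together with (13) and $t_n\to t$, this proves (12).

### 5.5 Conclusion

Let $z$ be any point of the cell containing $S\in\mathcal S$. Every $x\in S$ satisfies $|z-x|\le M\sqrt n\le r\sin\delta$, so the angle between $z$ and $x$ is at most $\delta$. Averaging gives $\langle z/|z|,f_S\rangle\ge\cos\delta$.

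Thus the cells of the classes in $\mathcal S$ lie in the part of $\mathbb B$ whose directions belong to $F^\delta$. By (10) and (11),
$$\frac{|A|}4\le|\mathcal S|M^n\le\sigma(F^\delta)\operatorname{vol}\mathbb B\le\sigma(F^\delta)\,e^{3\delta n}|V|.$$
By (12), Theorem 9 applies to $F$, and (9) follows. Let $\delta\to0$ sufficiently slowly with $n$, and use (5). This gives the sets $V_n$ in Theorem 3.

Any proper colouring of $V_n$ needs at least $(\beta(R)-o(1))^n$ colours. Averaging over translates of $V_n$ gives the reciprocal bound for $m_1(\mathbb R^n)$. Since $\beta(R)\to1+\sqrt2$ as $R\to\infty$, part 1 follows.

A sphere of radius at most $R$ in $\mathbb R^n$ is isometric to a hyperplane section of $S_R^n$. This gives the lower bound in part 2. For $R\le\sqrt3/2$ it matches Rogers's upper bound $(2R+o(1))^n$. ∎

## 6. What remains open

We have not determined the exponential growth rate of $\chi(\mathbb R^n)$. The lower and upper bases are now $2.414\ldots$ and $2.598\ldots$. Our error terms also tend to zero very slowly.

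Theorem 1 settles the two-family problem on the exponential scale. It settles the one-family problem whenever an optimal pair can be taken with $\mathcal A'=\mathcal B'$, but not for all parameters. Long's question [17] about patterns on three sets is not addressed here.
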